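\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theo}{\bf Theorem}[section]
\newtheorem{cor}{\bf Corollary}[section]
\newtheorem{defi}{\bf Definition}[section]
\newtheorem{nota}{\bf Notation}[section]
\newtheorem{lem}{\bf Lemma}[section]

\begin{document}
\begin{center}
{\bf Vertex-transitive triangle buildings from ovals in non-desarguesian planes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\Pi$ be the plane of an even planar function (for instance, any commutative semifield plane of odd order or any Coulter--Matthews plane), or a Hughes plane over a regular nearfield. We construct a building of type $\tilde A_2$ in which \emph{every} vertex link is $\Pi$, together with a uniform lattice that is transitive on the vertices of each type. For the Hughes planes, and for planar functions in characteristic $p\not\equiv 2 \pmod 3$, the lattice can be taken transitive on all vertices. Hence every odd prime power which is not a prime is the order of a building that has a uniform lattice and no desarguesian link. To our knowledge, just one such building was known before. It has order $9$, and Radu (2017) found it by computer.
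\end{abstract}

\section{Introduction}

A \textbf{triangle building} (or building of type $\tilde A_2$) is a simply connected two-dimensional simplicial complex $\Delta$ in which the link of each vertex is the incidence graph of a projective plane. This agrees with the usual definition by a theorem of Tits \cite{tits}. The vertices fall into three \textbf{types}, and each triangle has one vertex of each type. We consider only finite planes. All the links then have the same order, called the \textbf{order} of $\Delta$. A \textbf{uniform lattice} on $\Delta$ is a group of automorphisms with finite vertex stabilizers and finitely many orbits of vertices.

The links of the classical (Bruhat--Tits) triangle buildings are desarguesian. Ronan \cite{ron2} constructed buildings with arbitrary links, but his method supplies no lattice. Lattices on non-classical buildings have been obtained from Singer difference sets by Ronan \cite{ron1}, Kantor \cite{kan}, Essert \cite{ess} and Witzel \cite{wit}, and from triangle presentations by Cartwright, Mantero, Steger and Zappa \cite{cmsz} and Lou\'e \cite{lou}. In all these examples the links are still desarguesian.

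Kantor \cite{kan} asked in 1986 for an example with non-desarguesian links, and Howie \cite{how} raised a related question in 1989. Radu \cite{rad} answered both by a computer search. He found a building all of whose links are the Hughes plane of order $9$, with a lattice acting regularly on its vertices. As far as we know, this is the only building in the literature with a uniform lattice and no desarguesian link (see \cite{lou,tw} for recent accounts of the known lattices). This leaves the following problem.

\medskip
\textbf{Problem}: Are there infinitely many non-desarguesian planes $\Pi$ such that some building with all links isomorphic to $\Pi$ has a uniform lattice? Can the lattice be vertex-transitive?
\medskip

We answer both questions in the affirmative. The first step is to turn them into a question about arrays with prescribed marginals.

\begin{defi}
A group $N$ of collineations of a finite projective plane $\Pi$ is \textbf{admissible} if it is abelian and each point and each line either is fixed by $N$ or has trivial stabilizer. The \textbf{orbit matrix} $M$ of $(\Pi,N)$ has a row for each orbit of lines and a column for each orbit of points. Its entry is the number of orbits of flags made up of a line from the first orbit and a point from the second.
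\end{defi}

Let $\Omega$ be a finite set with a distinguished subset $\Omega_0$. An $\Omega\times\Omega$ matrix is a \textbf{copy} of $M$ if it becomes $M$ when its rows are relabelled by the line orbits and its columns by the point orbits. We require that both relabellings carry $\Omega_0$ onto the set of fixed elements. Otherwise they need not be related to each other.

Let $T$ be a finite multiset of triples $(x_1,x_2,x_3)\in\Omega^3$. We may view $T$ as an array in which the symbol $x_3$ is written in the cell $(x_1,x_2)$. Its \textbf{marginals} are the matrices $T_{ij}$, where $T_{ij}(x,y)$ counts the triples with $x_i=x$ and $x_j=y$.

\begin{defi}
We call $T$ a \textbf{gluing array} for $(\Pi,N)$ if
\begin{itemize}
\item[(G1)] $T_{12}$, $T_{23}$ and $T_{31}$ are copies of $M$, and
\item[(G2)] no triple of $T$ has exactly two of its three entries in $\Omega_0$.
\end{itemize}
It is \textbf{cyclic} if it is invariant under the rotation $(x_1,x_2,x_3)\mapsto(x_3,x_1,x_2)$.
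\end{defi}

When $N$ is trivial, a cyclic gluing array is a triangle presentation in the sense of \cite{cmsz}. The next result is an application of complexes of groups, in the manner of Essert \cite{ess}.

\begin{theo}\label{glue}
Let $N$ be an admissible group of $\Pi$, and suppose $(\Pi,N)$ has a gluing array. Then there is a triangle building $\Delta$, all of whose links are isomorphic to $\Pi$, with a uniform lattice that is transitive on the vertices of each type and has vertex stabilizers isomorphic to $N$. If the array is cyclic, this lattice has index three in a vertex-transitive uniform lattice.
\end{theo}

\textbf{Proof:} We first state what we use from \cite[Chapter III.$\mathcal C$]{bh}. Let $Y$ be a finite connected complex of equilateral triangles, each with three distinct vertices. A complex of groups over $Y$ consists of a group $G_\sigma$ for each cell, an embedding of $G_\sigma$ in the group of each face of $\sigma$, and twisting elements $g_{v,e,t}\in G_v$. There is one twisting element for each chain (vertex $v$) $\subset$ (edge $e$) $\subset$ (triangle $t$), and it must conjugate the direct embedding $G_t\to G_v$ to the one through $G_e$.

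The \emph{developed link} at $v$ is the following graph. Its vertices are the pairs $(gG_e,e)$ and its edges are the pairs $(gG_t,t)$, where $g\in G_v$ and $e,t$ contain $v$. The ends of $(gG_t,t)$ are $(g\,g_{v,e,t}^{-1}G_e,\,e)$ for the two sides $e$ of $t$ at $v$. Suppose that every developed link has girth at least $6$. Then the complex of groups is non-positively curved. By \cite[Theorem III.$\mathcal C$.4.17]{bh}, its fundamental group $\Gamma^+$ acts on a CAT(0) triangle complex $\Delta$ with quotient $Y$ and stabilizers $G_\sigma$, and the links of $\Delta$ are the developed links.

Now let $T$ be a gluing array. Let $Y$ have three vertices $v_i$, $i\in\mathbb Z/3$, and an edge $e_i(x)$ from $v_{i-1}$ to $v_i$ for each $x\in\Omega$. For each member $(x_1,x_2,x_3)$ of $T$, counted with multiplicity, attach a triangle along $e_1(x_1),e_2(x_2),e_3(x_3)$. Put $G_\sigma=N$ when $\sigma$ is a vertex, an edge labelled by an element of $\Omega_0$, or a triangle with three such sides. Put $G_\sigma=1$ otherwise. The embeddings are the inclusions. As $N$ is abelian, any choice of twisting elements is allowed.

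Fix $v=v_i$. By (G1) we may identify the edges $e_i(x)$ with the line orbits, the edges $e_{i+1}(x)$ with the point orbits, and the triangles with the flag orbits, in a way that respects incidence. Choose a representative $\tilde e$ (a line or a point) for each of these edges, and a representative flag $\tilde t$ for each triangle. The stabilizer of $\tilde e$ in $N$ is $G_e$, and by (G2) the stabilizer of $\tilde t$ is $G_t$. Choose $g_{v,e,t}\in N$ so that $g_{v,e,t}^{-1}\tilde e$ is the member of $\tilde t$ in the orbit $e$. Then
$$(gG_e,e)\mapsto g\tilde e,\qquad (gG_t,t)\mapsto g\tilde t$$
is an isomorphism from the developed link at $v$ onto the incidence graph of $\Pi$, which has girth $6$.

We thus obtain $\Gamma^+$ and $\Delta$. The edges of $\Delta$ are geodesics of a CAT(0) space, so they are determined by their ends. Since the links have no multiple edges, $\Delta$ is simplicial. Hence it is a triangle building with all links $\Pi$. Some triangle has trivial stabilizer, so $\Gamma^+$ acts faithfully. This proves the first assertion.

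Suppose that $T$ is cyclic. Number the copies of each repeated triple, and let the rotation preserve these numbers. This gives an automorphism $\rho$ of $Y$ of order three with $\rho(v_i)=v_{i+1}$. Make the above choices at $v_1$, and carry them to $v_2$ and $v_3$ by $\rho$. Then $\rho$ preserves all the groups, embeddings and twisting elements. So it acts on the universal group $U$ of the complex of groups, which is generated by the $G_\sigma$ and a letter $a_{\sigma\sigma'}$ for each proper face $\sigma'$ of each cell $\sigma$ (see \cite[III.$\mathcal C$.3]{bh}).

Let $P(\sigma)\subset U$ be the set of elements represented by paths from $v_1$ to $\sigma$. The cells of $\Delta$ over $\sigma$ are the cosets $cG_\sigma$ with $c\in P(\sigma)$, and the face of $cG_\sigma$ over $\sigma'$ is $c\,a_{\sigma\sigma'}^{-1}G_{\sigma'}$. The group $\Gamma^+=P(v_1)$ acts by left multiplication. For $i\in\mathbb Z/3$ and $\gamma\in P(\rho^iv_1)$, the map
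$$cG_\sigma\mapsto \gamma\,\rho^i(c)\,G_{\rho^i\sigma}$$
is therefore an automorphism of $\Delta$ lying over $\rho^i$. These maps form a group that contains $\Gamma^+$ with index three and permutes the types cyclically. $\Box$

\medskip
It remains to find gluing arrays. Our main construction takes its idea from Bagchi and Bagchi \cite{bb}, who faced a different problem of prescribed marginals in their work on triple arrays. They view a plane of odd order from a flag $(\infty,\ell_\infty)$ tangent to an oval. They fill their array by a rule read off from the oval, and let points of $\ell_\infty$ displace the entries along a transversal. They also index the tangents by a derangement, which prevents a clash at infinity.

We apply this plan to the plane of an even planar function, whose affine part is partitioned into ovals, all tangent to one flag. The orbit matrix records which lines are secants, tangents and passants of these ovals. The tangents supply the transversal, and a transposition of labels does the work of the derangement. The outcome is Theorem 2.2. The Hughes planes can be treated by a shorter argument (Theorem 2.1). Together these theorems give:

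\begin{cor}\label{orders}
Let $q$ be an odd prime power which is not a prime. Then there are a non-desarguesian plane $\Pi$ of order $q$ and a triangle building, with all links isomorphic to $\Pi$, that has a uniform lattice. If $q\not\equiv2\pmod 3$, the lattice can be taken vertex-transitive.
\end{cor}

This covers every odd order for which a non-desarguesian plane is known. None of these buildings is classical, so the lattices have no infinite linear images, by Bader, Caprace and L\'ecureux \cite{bcl}.

Unlike Radu's lattice, ours have non-trivial vertex stabilizers, of order $2$ or $q$. We do not decide whether infinitely many non-desarguesian planes have triangle presentations. The even orders also remain open, as does vertex-transitivity when $q\equiv 2\pmod 3$.

\section{Construction}

We start with the Hughes planes, for which a gluing array can be borrowed from the desarguesian plane of the same order. For the planes of planar functions, the array will have to be built from the ovals.

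\medskip
\textbf{The Hughes planes.}

Let $r$ be an odd prime power, $q=r^2$ and $K=\mathbb F_q$, and write $\bar x=x^r$. The \textbf{regular nearfield} of order $q$ is $K$ with the product $x\circ y=xy$ if $y$ is a square, and $x\circ y=\bar xy$ otherwise. We recall the \textbf{Hughes plane} over this nearfield (see \cite{hug} and \cite[Section 5.4]{dem}). Its points are the non-zero vectors $x\in K^3$, where $x$ is identified with $(x_1\circ k,x_2\circ k,x_3\circ k)$ for all $k\ne0$. Its lines are given by the equations
$$V(x)+t\circ W(x)=0,$$
where $t\in K$ and $V,W$ are independent linear forms with coefficients in $\mathbb F_r$. This plane is non-desarguesian. Using the field product in place of $\circ$ gives $PG(2,q)$. On both planes, $\kappa:x\mapsto\bar x$ is a collineation of order two, so $\langle\kappa\rangle$ is admissible.

The idea that different planes can have the same quotient by an involution is due to Moorhouse \cite{moo}. We verify the case that we need.

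\begin{lem}\label{same}
The Hughes plane and $PG(2,q)$ have the same orbit matrix under $\langle\kappa\rangle$, with fixed elements corresponding to fixed elements.
\end{lem}

\textbf{Proof:} In either plane, the vectors representing the point $x$ or its image under $\kappa$ form the set $K^\times x\cup K^\times\bar x$. In either plane, the point is fixed exactly when $\bar x\in K^\times x$. This identifies the point orbits.

The map $\kappa$ takes the line with data $(V,W,t)$ to the line with data $(V,W,\bar t)$. For every $w\in K$ we have $\{t\circ w,\bar t\circ w\}=\{tw,\bar tw\}$. So the union of these two lines consists of the same point orbits in both planes. An orbit of lines is determined by its union, and it is a fixed line exactly when the union has $q+1$ points. This identifies the line orbits.

Finally, in either plane an entry of the orbit matrix is non-zero exactly when the point orbit lies in the union of the line orbit. No entry exceeds $1$, since that would put two distinct points on two distinct lines. $\Box$

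\begin{theo}\label{hughes}
Let $\Pi$ be the Hughes plane over the regular nearfield of order $r^2$, where $r$ is any odd prime power. Then some triangle building with all links isomorphic to $\Pi$ has a vertex-transitive uniform lattice with vertex stabilizers of order two.
\end{theo}

\textbf{Proof:} By Theorem \ref{glue} and Lemma \ref{same}, it is enough to find a cyclic gluing array for $(PG(2,q),\langle\kappa\rangle)$. Take $A=\mathbb F_{q^3}^\times/K^\times$ as the point set of $PG(2,q)$. The lines are the sets $aD$, $a\in A$, where $D$ consists of the points of trace zero over $K$. Following \cite{cmsz}, put
$$S=\{(a,\;ad,\;ad^{1+q}) : a\in A,\ d\in D\}.$$
Since $D^q=D$ and $d^{1+q+q^2}=1$ in $A$, the set $S$ is invariant under rotation. The map $(a,b,c)\mapsto(aD,b)$ is a bijection from $S$ onto the set of flags. Hence any two entries of a triple in $S$ determine the third.

If we use an $\mathbb F_r$-basis of $\mathbb F_{r^3}$ as a $K$-basis of $\mathbb F_{q^3}$, then $\kappa$ becomes the automorphism $x\mapsto x^{r^3}$. This preserves $D$ and $S$. Let $\Omega$ be the set of orbits of $\kappa$ on $A$, and let $\Omega_0$ consist of the orbits of size one. Let $T$ contain, for each orbit of $\kappa$ on $S$, its image in $\Omega^3$.

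Then $T$ is invariant under rotation. The above bijection shows that $T_{12}$ is a copy of the orbit matrix, so (G1) holds. If $\kappa$ fixes two entries of a triple in $S$, it fixes the third, so (G2) holds. $\Box$

\medskip
\textbf{Construction from ovals.}

\begin{nota}
Let $F$ be the field of odd order $q=p^h$, with $p$ prime. Let $f:F\to F$ be \textbf{planar}, that is, $x\mapsto f(x+a)-f(x)$ is a bijection for every $a\ne0$. We assume that $f$ is \textbf{even}, $f(-x)=f(x)$, and we normalize it so that $f(0)=0$.

The projective plane $\Pi(f)$ of Dembowski and Ostrom \cite{do} has the points $(x,y)\in F^2$, the points $(a)$ for $a\in F$, and a point $\infty$. Its lines are
\begin{align*}
[a,b]&=\{(x,f(x-a)+b):x\in F\}\cup\{(a)\} &&(a,b\in F),\\
[c]&=\{(c,y):y\in F\}\cup\{\infty\} &&(c\in F),\\
\ell_\infty&=\{(a):a\in F\}\cup\{\infty\}.
\end{align*}
Let $N\cong(F,+)$ act by $(x,y)\mapsto(x+s,y)$ and $(a)\mapsto(a+s)$, for $s\in F$. It fixes $\infty$ and $\ell_\infty$, and acts freely on the other points and lines. So it is admissible.

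Put $\Omega=F\cup\{*,\infty\}$ and $\Omega_0=\{\infty\}$. The point orbits $C_y=F\times\{y\}$, $\ell_\infty\setminus\{\infty\}$ and $\{\infty\}$ get the labels $y$, $*$ and $\infty$, respectively. The line orbits $\{[a,b]:a\in F\}$, $\{[c]:c\in F\}$ and $\{\ell_\infty\}$ get the labels $b$, $*$ and $\infty$, respectively. Finally, put $\mu(y)=|f^{-1}(y)|$, $Q=f(F^\times)$ and $Q'=F^\times\setminus Q$.
\end{nota}

\begin{lem}\label{ovals}
(a) The function $\mu$ is $2$ on $Q$, $1$ at $0$, and $0$ on $Q'$. In particular $|Q|=|Q'|=(q-1)/2$.

(b) Each $C_y\cup\{\infty\}$ is an oval with tangent $\ell_\infty$ at $\infty$. The line $[a,b]$ is a secant, tangent or passant of it according as $y-b\in Q$, $y=b$ or $y-b\in Q'$.

(c) For $b,y\in F$, the orbit matrix has the entries
$$M(b,y)=\mu(y-b),\qquad M(b,*)=M(*,y)=1.$$
Also $M(*,\infty)=M(\infty,*)=M(\infty,\infty)=1$. All other entries are $0$.
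\end{lem}

\textbf{Proof:} Suppose $f(x)=f(x')$ with $a=x-x'\ne0$. Then both $z=x'$ and $z=-x$ solve $f(z+a)=f(z)$. By planarity $x'=-x$, and (a) follows. The line $[a,b]$ meets $C_y$ in $\mu(y-b)$ points, while $[c]$ meets $C_y$ once and contains $\infty$. This gives (b).

For a line other than $\ell_\infty$, the stabilizer in $N$ is trivial. So the entries in its row of $M$ count its points in the various point orbits. The flags on $\ell_\infty$ form two orbits, one for each point orbit on this line. This gives (c). $\Box$

\medskip
\textbf{Remark}. Odd order is essential here. An involutory collineation of a plane of order $q$ fixes at least $q+1$ points, so no group of even order can act as $N$ does.

Note also that the three marginals of a gluing array cannot all be $M$ itself. There would be a triple $(\infty,*,z)$ with $M(z,\infty)>0$, so that $z\in\{*,\infty\}$. But $z=*$ is excluded by $M(*,*)=0$, and $z=\infty$ by (G2). To get around this we use the transposition $\tau$ of $\Omega$ that interchanges $0$ and $*$. Thus an orbit at infinity trades labels with an oval, or with the set of its tangents other than $\ell_\infty$.

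\medskip
The set $Q$ is known to behave like the set of non-zero squares; see Weng, Qiu, Wang and Xiang \cite{wqwx}. We prove the two properties that we need, using an argument on character sums that is familiar from the theory of bent functions \cite{ksw}.

\begin{lem}\label{Q}
(a) Let $t\in\mathbb F_p^\times$. Then $tQ=Q$ if $\left(\frac tp\right)^h=1$, and $tQ=Q'$ otherwise. In particular, $-Q=Q$ if $q\equiv1\pmod4$, and $-Q=Q'$ if $q\equiv3\pmod4$.

(b) If $q\equiv1\pmod 4$, there is a bijection $\pi:Q\to Q'$ with $\pi(a)-a\in Q$ for all $a\in Q$.
\end{lem}

\textbf{Proof:} Put $\chi=\mu-1$, so that $\chi$ is $1$ on $Q$, $-1$ on $Q'$ and $0$ at $0$.

(a) Let $\zeta=e^{2\pi i/p}$ and $g=\sum_{x\in\mathbb F_p}\zeta^{x^2}$. For a non-trivial additive character $\psi$ of $F$, put
$$s(\psi)=\sum_x\psi(f(x))=\sum_y\chi(y)\psi(y).$$
Planarity gives $|s(\psi)|^2=q$. The same holds for all the conjugates of $s(\psi)$ and of $g^h$. There is only one prime of $\mathbb Z[\zeta]$ above $p$, so $s(\psi)/g^h$ is a unit, and all its conjugates have modulus $1$. By Kronecker's theorem it equals $\pm\zeta^j$ for some $j$.

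By Lemma \ref{ovals}(a), $s(\psi)\equiv1\pmod 2$ in $\mathbb Z[\zeta]$, and likewise $g\equiv 1\pmod 2$. So $\zeta^j\equiv1\pmod2$. If $\zeta^j\neq1$ then $1-\zeta^j$ has the odd norm $p$, which is impossible. Hence $s(\psi)=\pm g^h$.

The Galois automorphism $\zeta\mapsto\zeta^t$ multiplies $g$ by $\left(\frac tp\right)$. Therefore
$$\sum_y\chi(t^{-1}y)\psi(y)=\left(\frac tp\right)^h\sum_y\chi(y)\psi(y).$$
This also holds for trivial $\psi$, as both sides vanish. Fourier inversion gives (a).

(b) Let $a\ne0$. By planarity, $f(x)-f(x')=a$ has one solution for each non-zero value of $x-x'$. So $\sum_y\mu(y)\mu(y-a)=q-1$, and hence $\sum_y\chi(y)\mu(y-a)=-1$. Let $n(a)$ and $n'(a)$ count the elements $y$ of $Q$ and of $Q'$, respectively, with $y-a\in Q$. Then
$$\chi(a)+2\,(n(a)-n'(a))=-1.$$
Since $Q=-Q$, the sum $n(a)+n'(a)$ is $(q-3)/2$ for $a\in Q$ and $(q-1)/2$ for $a\in Q'$. It follows that $n'(a)=(q-1)/4$ for $a\in Q$, and $n(a)=(q-1)/4$ for $a\in Q'$. Thus joining $a\in Q$ to $b\in Q'$ when $b-a\in Q$ gives a regular bipartite graph of positive degree. By K\"onig's theorem it has a perfect matching. $\Box$

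\medskip
We now construct the arrays, beginning with the cyclic ones.

\begin{lem}\label{cyclic}
Suppose that there is an additive map $\omega:F\to F$ with $1+\omega+\omega^2=0$ and $\omega Q=Q$. Then $(\Pi(f),N)$ has a cyclic gluing array.
\end{lem}

\textbf{Proof:} Consider the directed multigraph on $\Omega$ with $M(x,\tau y)$ arcs from $x$ to $y$. By Lemma \ref{ovals}(c), its arcs are the following.
\begin{itemize}
\item[(i)] A loop at each $a\in F^\times$, and two arcs $a\to b$ whenever $a,b\in F^\times$ and $b-a\in Q$.
\item[(ii)] Two arcs $0\to a$ for each $a\in Q$, and one arc $a\to0$ for each $a\in F^\times$.
\item[(iii)] One arc $*\to a$ for each $a\in F^\times$, and two arcs $a\to*$ for each $a\in-Q$.
\item[(iv)] The arcs $\infty\to0$, $0\to*$ and $*\to\infty$, and a loop at each of $0,*,\infty$.
\end{itemize}
Write $\langle x,y,z\rangle$ for the closed walk $x\to y\to z\to x$, taken up to rotation. It suffices to partition the arcs in (i)--(iii) into such walks. Indeed, let $T$ consist of the three rotations of $(x,y,z)$ for each walk of the partition, the three rotations of $(\infty,0,*)$, and the triples $(0,0,0)$, $(*,*,*)$, $(\infty,\infty,\infty)$. Then $T$ is cyclic and satisfies (G2). Each of its three marginals is the matrix $(M(x,\tau y))$, which is a copy of $M$.

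Note that $\omega^3=1$. For $j=1,2$, let $W_j$ be the set of walks
$$\langle x,\;x+d,\;x+d+\omega^jd\rangle,\qquad x\in F,\ d\in Q.$$
The steps of such a walk are $d$, $\omega^jd$ and $\omega^{2j}d$. So each ordered pair $(x,y)\in F^2$ with $y-x\in Q$ is a step of exactly one walk of $W_j$. The walks of $W_1$ through $0$ are the $\langle0,a,-\omega^2a\rangle$, and those of $W_2$ are the $\langle0,a,-\omega a\rangle$, with $a\in Q$.

Let $W$ be the multiset union of $W_1$ and $W_2$, with the walks through $0$ deleted. Then $W$ uses all the arcs in (i) except the loops and the arcs
\begin{equation}\label{left}
a\to-\omega^2a,\qquad a\to-\omega a\qquad(a\in Q).
\end{equation}
(If the two arcs displayed have the same ends, both parallel arcs are left unused.)

\emph{Case 1: $q\equiv3\pmod4$.} Here $-Q=Q'$. For each $a\in Q$, add to $W$ the walks
$$\langle0,a,-\omega^2a\rangle,\quad\langle0,a,a\rangle,\quad\langle*,a,-\omega a\rangle,\quad\langle*,-a,-a\rangle.$$
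Their middle steps are the arcs (\ref{left}) and the loops in (i). They leave $0$ twice for each element of $Q$, and enter $0$ once from each element of $Q'\cup Q$. They leave $*$ once for each element of $Q\cup Q'$, and enter $*$ twice from each element of $-Q$. This is the required partition.

\emph{Case 2: $q\equiv1\pmod4$.} Here $-Q=Q$. Take $\pi$ from Lemma \ref{Q}(b). For $a\in Q$, put $b=\pi(a)$ and $m=b+\omega(b-a)$. Then $\langle a,b,m\rangle\in W_1$. Since $a-b\in Q$ and $m-a=\omega^2(a-b)$, we also have $\langle b,a,m\rangle\in W_2$. As $m-b\in Q$ and $-b\notin Q$, we have $m\ne0$. So both walks belong to $W$. Different elements $a$ give different walks, because three vertices cannot contain two of the disjoint pairs $\{a,\pi(a)\}$.

For each $a\in Q$, replace these two walks by $\langle a,a,m\rangle$ and $\langle b,b,m\rangle$. This uses up the loops in (i) and releases the arcs $a\to b$ and $b\to a$. Now add, for each $a\in Q$, the walks
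$$\langle0,a,-\omega^2a\rangle,\quad\langle0,a,b\rangle,\quad\langle*,a,-\omega a\rangle,\quad\langle*,b,a\rangle.$$
Their middle steps are the arcs (\ref{left}) and the released arcs. As $a$ runs over $Q$, so do $-\omega a$ and $-\omega^2a$, while $b$ runs over $Q'$. Hence their other steps are exactly the arcs in (ii) and (iii). $\Box$

\medskip
If we give up the cyclic symmetry, no hypothesis on $Q$ is needed.

\begin{lem}\label{general}
For every even planar function $f$, the pair $(\Pi(f),N)$ has a gluing array.
\end{lem}

\textbf{Proof:} For $t\in\mathbb F_p^\times$, let $M_t$ be the matrix defined like $M$, but with $tQ$ in place of $Q$. Multiplying the labels in $F$ by $t$ shows that $M_t$ is a copy of $M$. Its transpose is $M_{-t}$. So we may work with $T_{13}$ instead of $T_{31}$.

We start from a multiset $B$ of triples from $F$, which accounts for the secants. If $h$ is odd, choose non-squares $\alpha,\beta\in\mathbb F_p$ with $\alpha+\beta=1$. They exist because the non-squares and their images under $x\mapsto1-x$ are two subsets of size $(p-1)/2$ of the $(p-2)$-element set $\mathbb F_p\setminus\{0,1\}$. Let $B$ consist of two copies of
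$$\{(x,\;x-\alpha d,\;x+\beta d):x\in F,\ d\in Q\}.$$
If $h$ is even, then $tQ=Q$ for all $t\in\mathbb F_p^\times$. In this case let $B$ be the multiset union of
$$B_1=\{(x,\tfrac{x+z}2,z):z-x\in Q\}\quad\text{and}\quad B_2=\{(x,y,\tfrac{x+y}2):y-x\in Q\}.$$

The tangents correspond to the transversal $\{(x,x,x):x\in F\}$. We let $*$ displace its entries, as in the classical prolongation of a Latin square. That is, we adjoin to $B$ the triples
$$(x,x,*),\quad(x,*,x),\quad(*,x,x)\qquad(x\in F).$$
Call the result $T$. On the rows and columns in $F\cup\{*\}$, the marginals $T_{12},T_{13},T_{23}$ agree with $M_{-\alpha},M_\beta,M$ if $h$ is odd, and with $M,M,M$ if $h$ is even. We modify $T$ in three steps, so that $T_{23}$ becomes the matrix $(M(\tau y,\tau z))$.

\emph{Step 1.} We interchange the rows $0$ and $*$ of $T_{23}$ in the columns $z\in F^\times$, changing no other entry of any marginal. In these columns, row $0$ is $2$ on $Q$ and $0$ on $Q'$, while row $*$ is constantly $1$. So we must move one unit from $(0,z)$ to $(*,z)$ for each $z\in Q$, and one unit from $(*,z)$ to $(0,z)$ for each $z\in Q'$.

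If $h$ is odd, then for each $d\in Q$ we make the replacement
$$(\alpha d,0,d),\ (\alpha d,*,\alpha d)\quad\longrightarrow\quad(\alpha d,*,d),\ (\alpha d,0,\alpha d).$$
This leaves $T_{12}$ and $T_{13}$ unchanged. It has the required effect on $T_{23}$ because $\alpha Q=Q'$.

If $h$ is even, take $\pi$ from Lemma \ref{Q}(b). For each $a\in Q$, put $b=\pi(a)$ and $m=(a+b)/2$, and make the replacement
\begin{align*}
&(a,m,b),\ (b,m,a),\ (a,0,-a),\ (a,*,a),\ (b,*,b)\\
\longrightarrow\quad&(a,m,a),\ (b,m,b),\ (a,0,b),\ (a,*,-a),\ (b,*,a).
\end{align*}
The first three triples removed belong to $B_1$. No triple is removed twice, as one sees from the first and last entries. The two lists have the same $(1,2)$ marginal and the same $(1,3)$ marginal. In $T_{23}$, one unit moves from $(0,-a)$ to $(*,-a)$, and one from $(*,b)$ to $(0,b)$. This is the required effect.

\emph{Step 2.} In the same way we interchange the columns $0$ and $*$ of $T_{23}$ in the rows $y\in F^\times$. If $h$ is odd, then for each $d\in Q$ we make the replacement
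$$(-\beta d,-d,0),\ (-\beta d,-\beta d,*)\quad\longrightarrow\quad(-\beta d,-d,*),\ (-\beta d,-\beta d,0).$$
This works because, in these rows, column $0$ is $2$ on $-Q$ and $0$ on $-Q'=-\beta Q$. If $h$ is even, we repeat Step 1 with the second and third coordinates interchanged, now drawing on $B_2$ and the triples $(x,x,*)$. In both cases, the triples removed in this step were left untouched by Step 1.

\emph{Step 3.} Remove $(*,0,0)$, and add
$$(*,0,\infty),\quad(*,\infty,0),\quad(\infty,*,*),\quad(\infty,\infty,\infty).$$
Each of $T_{12}$ and $T_{13}$ gains a unit at $(*,\infty)$, $(\infty,*)$ and $(\infty,\infty)$, and is otherwise unchanged. So these marginals are now matrices of the form $M_t$. The marginal $T_{23}$ loses its unit at $(0,0)$, and gains units at $(*,*)$, $(0,\infty)$, $(\infty,0)$ and $(\infty,\infty)$. Its entries at $(0,*)$ and $(*,0)$ are still $1$. Together with Steps 1 and 2, this shows that $T_{23}(y,z)=M(\tau y,\tau z)$ for all $y,z\in\Omega$. Thus (G1) holds. Only the four triples just added involve $\infty$, so (G2) holds too. $\Box$

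\begin{theo}\label{main}
Let $f$ be an even planar function on a field $F$ of odd order $q=p^h$. Then some triangle building with all links isomorphic to $\Pi(f)$ has a uniform lattice that is transitive on the vertices of each type, with vertex stabilizers isomorphic to $(F,+)$. The building and the lattice can be chosen so that the lattice is vertex-transitive if $p\not\equiv2\pmod3$, and also if $f$ is a power map and $q\equiv1\pmod3$.
\end{theo}

\textbf{Proof:} The first assertion follows from Lemma \ref{general} and Theorem \ref{glue}. For the second, it is enough to find $\omega$ as in Lemma \ref{cyclic}. If $p=3$, take $\omega=1$. If $p\equiv1\pmod3$, take a primitive cube root of unity $\omega\in\mathbb F_p$. It is a square in $\mathbb F_p$, so $\omega Q=Q$ by Lemma \ref{Q}(a). If $f$ is a power map, then $Q$ is the subgroup of index two in $F^\times$. When $q\equiv1\pmod3$, this subgroup contains a primitive cube root of unity, which serves as $\omega$. $\Box$

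\medskip
\textbf{Example: semifield planes and Coulter--Matthews planes.}

Let $\circ$ be a commutative semifield product on $(F,+)$, and put $f(x)=x\circ x$. Then $f$ is even, and it is planar since $f(x+a)-f(x)=2\,a\circ x+f(a)$. The substitution $(x,y)\mapsto(x,y-f(x))$ takes $[a,b]$ to the line $y=-2\,a\circ x+f(a)+b$. So $\Pi(f)$ is the plane of the semifield, and Theorem \ref{main} applies to every commutative semifield plane of odd order.

Coulter and Matthews \cite{cm} showed that $x^{(3^k+1)/2}$ is planar on $\mathbb F_{3^h}$ when $\gcd(k,2h)=1$, and that infinitely many of the resulting planes are not translation planes. The exponent is even because $k$ is odd. So each of these planes is the link of every vertex in a building with a vertex-transitive uniform lattice.

\medskip
\textbf{Proof of Corollary \ref{orders}:} Write $q=p^h$ with $h\ge2$. If $h$ is even, apply Theorem \ref{hughes}. If $h$ is odd, take $f(x)=x^{p+1}$. This function is even and planar, and $\Pi(f)$ is the non-desarguesian plane of one of Albert's twisted fields \cite{alb,do}. Apply Theorem \ref{main}, noting that $q\equiv p\pmod3$ when $h$ is odd. $\Box$

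\medskip
\textbf{A concrete instance}. The array depends only on $Q$ and the choices made in the proofs, so a small desarguesian case serves to illustrate it. Take $q=7$, $f(x)=x^2$, $Q=\{1,2,4\}$ and $\omega=2$. Lemma \ref{cyclic} gives the following cyclic gluing array. The cell in row $x$ and column $y$ lists the symbols $z$ with $(x,y,z)\in T$.
$$
\begin{array}{c|ccccccccc}
 &0&1&2&3&4&5&6&*&\infty\\ \hline
0&0&1,3&2,6& &4,5& & &\infty& \\
1&1&0&4,6&0,4& &6,*& & & \\
2&2& &0&5,*&1,5& &0,1& & \\
3&1& & &*&1,6&2,6& &2,3& \\
4&4&2,3& & &0&0,2&3,*& & \\
5&4& &3,4& & &*&1,3&1,5& \\
6&2&2,5& &4,5& & &*&4,6& \\
{*}& &5&3&3&6&5&6&*&0\\
\infty&*& & & & & & & &\infty
\end{array}
$$

\end{document}
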